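# A minimal diffeomorphism of the two-torus with simple Lebesgue spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $C^\infty$ area-preserving diffeomorphisms of $\mathbb T^2$ that are minimal, uniquely ergodic and mixing. They have simple Lebesgue spectrum, they are spreading in the sense of Kocsard and Koropecki, and they are dense in the closure of the area-preserving conjugates of translations. This answers the mixing questions of Kocsard and Koropecki. It also gives a smooth solution of Banach's problem in the lowest possible dimension.

## 1. Introduction

Let $\mu$ be Lebesgue measure on $\mathbb T^2=\mathbb R^2/\mathbb Z^2$, and let $\mathrm{Diff}_\mu$ be the group of $C^\infty$ diffeomorphisms preserving $\mu$. Let $\overline{\mathcal O}_\mu$ be the $C^\infty$ closure of the set of maps $HRH^{-1}$, where $R$ is a translation and $H\in\mathrm{Diff}_\mu$. Define $\overline{\mathcal O}$ in the same way with arbitrary smooth $H$.

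A generic element of these spaces is minimal and uniquely ergodic [FH]. Kocsard and Koropecki [KK] proved that it is also *weak spreading*. They pointed out that no topologically mixing element was known, and that it was unknown whether a minimal diffeomorphism of $\mathbb T^2$ can be topologically mixing. They also proposed a stronger property. A map $f$ with lift $\hat f$ is *spreading* if, for every nonempty open $U\subset\mathbb R^2$ and all $\varepsilon,R>0$, the set $\hat f^k(U)$ is $\varepsilon$-dense in some ball of radius $R$ for **all** large $k$. Weak spreading asks this for some $k$.

**Theorem.** *There is a dense set of $f\in\overline{\mathcal O}_\mu$ with all of the following properties.*

1. *$f$ has simple Lebesgue spectrum: for some real $v\in L^2(\mu)$, the functions $v\circ f^k$, $k\in\mathbb Z$, form an orthonormal basis of the mean-zero subspace of $L^2(\mu)$. In particular, $f$ is mixing.*
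2. *$f$ is uniquely ergodic and minimal.*
3. *$f$ is spreading.*

These maps are topologically mixing, and their smooth conjugates are dense in $\overline{\mathcal O}$. Their powers have Lebesgue spectrum of every finite multiplicity.

"Dense" cannot be improved to "residual". Periodic maps are dense in $\overline{\mathcal O}_\mu$, so a generic element has iterates converging to the identity. The dimension cannot be lowered either, since a circle diffeomorphism preserving a smooth positive density is conjugate to an isometry.

### Previous results

*Mixing.* Smooth area-preserving flows on $\mathbb T^2$ without fixed points are never mixing [K1]. With a degenerate fixed point they can be mixing [K2], and can have countable Lebesgue spectrum [FFK], but then they are not minimal. Minimal mixing examples exist on $\mathbb T^3$ [F], and minimal flows with countable Lebesgue spectrum exist on $\mathbb T^5$ [AFK].

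In 2014 Avila announced a smooth minimal diffeomorphism of $\mathbb T^2$ whose rotation set is a nontrivial segment (see [KPS]). Kocsard [Ko] proved that every such map is topologically mixing. The announced example therefore gives topological mixing together with minimality. However, such a map is never uniquely ergodic, and this argument gives no measure-theoretic mixing. I know of no earlier minimal smooth surface diffeomorphism that is mixing for an area form.

*Banach's problem.* This problem asks for a probability-preserving transformation with simple Lebesgue spectrum. It was solved in a September 2026 preprint of OpenAI [OA], by a smooth volume-preserving diffeomorphism of $\mathbb T^3$. That theorem does not assert minimality or unique ergodicity, and its construction uses the third coordinate to vary return times.

The corresponding mixing question on the disc (see [AFLXZ]) and the real-analytic case are not addressed here.

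### Method and credit

We use a variant of the Anosov–Katok method [AK] whose approximating maps are integrable twists. Several ideas on the spectral side come from [OA]:

- passing between twists by a slow drift;
- separating Fourier modes by adding a large integer to the speed;
- using many weak signals, realized by positive measures and centred at a conditional mean;
- renormalizing a spectral density to be constant.

There are three new ingredients. First, we vary return times inside thin annuli where the twist is a rational rotation, so no spare coordinate is needed (Lemma 4). Second, these annuli do not let us add a large integer to the speed directly, but five shears imitate this operation in measure (Lemma 3). Third, a random field of delays, in the spirit of Ornstein's random spacers [Or], performs the whole spectral correction in one perturbation (Section 4). It replaces the repeated passages and the prime sieve of [OA]. No result of [OA] is assumed.

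## 2. Twists and the induction

Write $e(t)=e^{2\pi it}$ and $Uv=v\circ f$. The spectral measure $\sigma_v^f$ on $\mathbb T$ is defined by $\langle U^kv,v\rangle=\int e(kz)\,d\sigma_v^f(z)$. We write $\beta(U)$ for the operator with spectral multiplier $\beta(z)$, and $Z_f(v)$ for the closed span of the $U^kv$, $k\in\mathbb Z$.

Call $v$ *flat* if $\sigma_v^f=dz$, that is, if its orbit is orthonormal. Norms of measures are total variation norms. For unit vectors, $\|\sigma_v^f-\sigma_{v'}^f\|\le2\|v-v'\|$.

**Definition.** A *twist* is a map $f$, together with a chart $H\in\mathrm{Diff}_\mu$, such that
$$H^{-1}fH(x,y)=(x+\phi(y),y).$$
Here $\phi$ is a smooth $1$-periodic real function, required to have the following properties.

- Its mean $a=\int_0^1\phi$ is rational.
- We have $\phi'\ne0$ on a specified closed interval $J\subset(0,1)$ of length greater than $0.9$.
- There are a rational $\delta>0$ and nine disjoint nondegenerate closed intervals $I_1<\dots<I_9$ in $(\max J,1)$, such that $\phi=a$ on $I_i$ for odd $i$ and $\phi=a+\delta$ on $I_i$ for even $i$.

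Put $\Phi(y)=\int_0^y(\phi-a)$, a periodic function. The maps
$$(x,y)\mapsto\big(x+a+N\Phi(y+1/N)-N\Phi(y),\ y+1/N\big)$$
are conjugate to translations by $(x,y)\mapsto(x+N\Phi(y),y)$. Letting $N\to\infty$ shows that every twist lies in $\overline{\mathcal O}_\mu$.

Twists are dense in $\overline{\mathcal O}_\mu$. Indeed, a rational translation is linearly conjugate to a translation by $(a,0)$. The latter is approximated by taking $\phi=a+\phi_0/k$, where $\phi_0$ is a fixed function as in the definition with mean zero.

The *circles* of a twist are the sets $H(\mathbb T\times\{y\})$, and its *main annulus* is $M_f=H(\mathbb T\times J)$. Let $\mathcal G_f$ be the closed invariant subspace of functions that, in the chart, have the form
$$v=\sum_{m\ne0}v_m(y)e(mx),\qquad v_m\in L^2(J).$$
For such $v$, the measure $\sigma_v^f=\sum_m(m\phi)_*(|v_m|^2dy)$ is absolutely continuous.

**Lemma 1.** *For every real $v\in\mathcal G_f$ there is a real flat $v'\in\mathcal G_f$ with $v\in Z_f(v')$ and $\|v-v'\|^2\le\|\sigma_v^f-dz\|$.*

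*Proof.* For large $m$, the function $v_0=1_J(y)\cos2\pi mx$ has an almost everywhere positive spectral density $p_0$. Let $p$ be the spectral density of $v$, and put
$$v'=(1_{p>0}\,p^{-1/2})(U)v+(1_{p=0}\,p_0^{-1/2})(U)v_0.$$
Each multiplier is real, even and square integrable for the relevant spectral measure. Thus $v'$ is real and flat. Moreover $v=\sqrt p\,(U)v'$, so $\|v-v'\|^2=\int(1-\sqrt p)^2\le\int|1-p|$. ∎

For the spreading property we use three terms. Let $p$ be a positive integer.

- A subset of $\mathbb R^2$ is *$p$-spread* if its open $1/p$-neighbourhood contains a closed ball of radius $p$.
- A twist is *$p$-dense* if each of its circles meets every open ball of radius $1/(2p)$.
- A twist is *$p$-folded* if, for some $R_0$, the lifted chart $\hat H$ sends every arc of horizontal extent at least $R_0$ and vertical extent at most $1$ to a $p$-spread set.

Sections 3–6 prove the following inductive step.

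**Proposition 2.** *Let $f$ be a twist, let $u,v\in\mathcal G_f$ be real with $v$ flat, and let $\varepsilon>0$. There are twists $f'_q$ such that $f'_q\to f$ in $C^\infty$ and $\mu(M_{f'_q})\to1$ as $q\to\infty$, with the following properties.*

*(a) For large $q$, there is a real flat $v'\in\mathcal G_{f'_q}$ with $\|v'-v\|<\varepsilon$ and $\operatorname{dist}(u,Z_{f'_q}(v'))<\varepsilon$.*

*(b) Every weak limit point of $f'_q$-invariant probability measures, as $q\to\infty$, agrees with $\mu$ on $M_f$.*

*(c) If $f$ is $p$-dense, then $f'_q$ is $p$-folded for large $q$.*

*(d) If $f$ is $p$-dense and $p$-folded, and $B\subset\mathbb R^2$ is an open ball of radius $1/p$, there is $k_0$ such that $(\hat f'_q)^k(B)$ is $p$-spread whenever $k,q\ge k_0$.*

### Proof of the Theorem

Choose real continuous mean-zero functions $u_n$ with $\|u_n\|_\infty\le1$. Choose them uniformly dense among such functions, with each one repeated infinitely often.

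Let $\Sigma(p,k)$ be the condition that $\hat f^k(B)$ is $p$-spread for every ball $B$ of radius $1/p$ centred in $p^{-1}\mathbb Z^2$. There are finitely many such balls modulo $\mathbb Z^2$, so by compactness this is an open condition on maps isotopic to the identity. Let $\Sigma(0,k)$ be vacuous.

Fix a complete metric on $\mathrm{Diff}_\mu\times L^2$. We construct twists $f_n$ with $\mu(M_{f_n})>1-1/n$, real flat vectors $v_n\in\mathcal G_{f_n}$, and open sets $\mathcal U_n\ni(f_n,v_n)$. These sets will have diameters tending to zero and satisfy $\overline{\mathcal U}_{n+1}\subset\mathcal U_n$. Start with any twist $f_1$, a vector $v_1$ given by Lemma 1, and an arbitrarily small $\mathcal U_1$.

At stage $n$, let $\bar u_n$ be the orthogonal projection of $u_n$ to $\mathcal G_{f_n}$. Apply Proposition 2 to $f_n,\bar u_n,v_n$ with a sufficiently small $\varepsilon\le1/n$. Let $p_n$ be the largest $p\le n$ for which $f_n$ is $p$-dense and $p$-folded, or $0$ if there is none. By (d), there is $k_n>k_{n-1}$ such that $f'_q$ satisfies $\Sigma(p_n,k)$ for all $k,q\ge k_n$.

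Take $(f_{n+1},v_{n+1})=(f'_q,v')\in\mathcal U_n$ with $q\ge k_n$ large. By (c), we may assume that $f_{n+1}$ is $p$-folded for each $p\le n$ for which $f_n$ is $p$-dense. We may also assume that the pair $(f,v)=(f_{n+1},v_{n+1})$ satisfies:

- **(i)** $\operatorname{dist}(\bar u_n,Z_f(v))<1/n$;
- **(ii)** $|\int u_i\,d\nu|<2/n$ for all $i\le n$ and all $f$-invariant probability measures $\nu$;
- **(iii)** if $n\ge2$, the conditions $\Sigma(p_{n-1},k)$ for $k_{n-1}\le k\le k_n$.

Here (i) follows from (a), and (ii) from (b). Condition (iii) holds for $f_n$, hence for nearby maps. All three conditions are open, so we can choose $\mathcal U_{n+1}$ on which they hold.

Let $(f,v)$ be the limit. It belongs to every $\mathcal U_n$, and $f\in\overline{\mathcal O}_\mu$. By (ii), $\mu$ is the only invariant probability measure. Since $\mu$ has full support, $f$ is minimal.

The vector $v$ is real, flat and of mean zero, because these conditions are closed. Fix $i$ and consider $n>i$ with $u_n=u_i$. Applying (ii) to the uniform measures on the circles of $f_n$ gives
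$$\|u_i-\bar u_n\|^2\le \frac1n+\frac4{(n-1)^2}.$$
Together with (i), this gives $u_i\in Z_f(v)$. Hence the orbit of $v$ spans the mean-zero subspace.

Finally, (ii) shows that, for each $p$, the twist $f_n$ is $p$-dense for all large $n$. Therefore $p_n\to\infty$, and (iii) shows that $f$ is spreading. ∎

## 3. Two geometric lemmas

Fix a twist $f$ and work in its chart. Choose $Q\in\mathbb N$ with $Qa,Q\delta\in\mathbb Z$. The maps below are defined on $\mathbb R^2$ and commute with the unit horizontal translation. They therefore also act on the cylinder $\mathcal C=\mathbb T\times\mathbb R$.

Put $\tau(\theta,s)=(\theta+a,s+1)$. A *shear of type* $\omega\in\{0,\delta\}$ is a map
$$(\theta,s)\mapsto(\theta,s)+g(\theta+\omega s)\,(-\omega,1),$$
where $g$ is smooth, $1/Q$-periodic and of mean zero. Shears preserve area and commute with $\tau$. Those of a given type form a group normalized by translations. A *word* is a composition of shears of alternating types, beginning and ending with type $0$.

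For an integer $c$, let $h_c(\theta,s)=(\theta+cs,s)$. On $\mathcal C$, this map also commutes with $\tau$.

**Lemma 3.** *For every $\varepsilon>0$ there are arbitrarily large integers $c$ and words $h$ of length five such that*
$$\int_{\mathbb T\times[0,1]}\min\{1,\operatorname{dist}_{\mathcal C}(h,h_c)\}\,d\theta\,ds<\varepsilon.$$

*Proof.* Use the coordinates $x_1=\theta$ and $x_2=\theta+\delta s$. A shear of type $0$ adds a function of $x_1$ to $x_2$. A shear of type $\delta$ adds a function of $x_2$ to $x_1$.

Let $\ell$ be a large multiple of $Q$, and set $c=\ell\delta$. For an initial point, put $b=\ell x_1$ and $t=\{\ell x_2-\ell x_1\}=\{cs\}$, where braces denote fractional parts. Apply the following discontinuous shears in order.

| Operation | $(\ell x_1,\ell x_2)$ mod $1$ afterwards |
|---|---|
| subtract $\{\ell x_1\}/\ell$ from $x_2$ | $(b,\ t)$ |
| add $(\lfloor\ell\{\ell x_2\}\rfloor+\{\ell x_2\})/\ell$ to $x_1$ | $(b+t,\ t)$ |
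| subtract $\{\ell x_1\}/\ell$ from $x_2$ | $(b+t,\ -b)$ |
| add $\{\ell x_2\}/\ell$ to $x_1$ | $(t,\ -b)$ |
| add $\{\ell x_1\}$ to $x_2$ | not needed |

Both $x_1$ and $x_2$ have increased by $t+O(1/\ell)$. So $\theta$ has increased by $\{cs\}+O(1/\ell)$ and $s$ by $O(1/\ell)$. The composition is thus uniformly $O(1/\ell)$-close to $h_c$ on $\mathcal C$.

The five shear functions are piecewise affine and $1/Q$-periodic. Modify each on a periodic set of relative measure at most $1/\ell$, making it smooth and of mean zero. All these shears preserve area on $\mathcal C/\tau$, where each $x_i$ is uniformly distributed modulo $1/Q$. The composition therefore changes on a subset of $\mathcal C/\tau$ of measure at most $5/\ell$. ∎

Fix a smooth function $\chi$ with $\chi(y+1)=\chi(y)+1$ and $\chi=0$ near $[0,\max I_9]$. For $N\in\mathbb N$, $\kappa\in(0,1]$ and a periodic function $r$, define
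$$\Theta(\theta,s)=\big(\theta+N\Phi(s/N)+\kappa\chi(s/N),\ s/N\big),$$
$$D(x,y)=(x,y+1),\qquad \Delta_r(\theta,s)=(\theta-\kappa,\ s+N+r(\theta-\kappa)).$$
When $N+r>0$, the vertical flow on $\mathcal C/\Delta_r$ is the special flow over the rotation by $\kappa$ with roof $N+r$.

**Lemma 4.** *Fix $\kappa$ and a word $h$ of length five. Let $r=r_N$ be smooth, $1/Q$-periodic and of mean zero, with $r_N/N\to0$ in $C^\infty$ along a sequence $N\to\infty$. For large $N$ there is a diffeomorphism $\Psi$ of Jacobian $1/N$ such that:*

1. *$\Psi\Delta_r=D\Psi$;*
2. *$\Psi^{-1}=h^{-1}\Theta^{-1}$ on the strip $y\in J$;*
3. *$F=\Psi\tau\Psi^{-1}$ lifts an element of $\mathrm{Diff}_\mu$ that tends to $f$ in $C^\infty$, and $N(y\circ F-y)\to1$ uniformly.*

*Proof.* Write $\Delta=\Delta_0$. Then $\Theta\Delta=D\Theta$ and $\Delta_r=G_r\Delta$, where $G_r$ is the shear of type $0$ with function $r$. Merging the three middle factors shows that
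$$G=(\Delta h\Delta^{-1})\,G_r^{-1}h^{-1}$$
is a word $G_9\cdots G_1$ of length nine. It satisfies $Gh\Delta_r=\Delta h$. Let $\omega_i$ and $g_i$ be the type and function of $G_i$. Then $\phi=a+\omega_i$ on $I_i$, and $g_i/N\to0$ in $C^\infty$.

We switch on $G_i$ inside $I_i$. Let $\psi_i$ be the periodic primitive of $g_i$ vanishing at $0$. Choose a closed interval $I_i'\subset\operatorname{int}I_i$. Choose a smooth $\chi_i:\mathbb R\to[0,1]$ rising from $0$ to $1$, with derivative supported in $\operatorname{int}I_i'$. Let $\tilde G_i$ be the time-one map of
$$(\dot\theta,\dot s)=(-\partial_s,\partial_\theta)\big[\chi_i(s/N)\,\psi_i(\theta+\omega_is)\big].$$
This map preserves area and changes $s$ by $o(N)$. It is the identity below $NI_i'$ and equals $G_i$ above $NI_i'$.

Put $\Psi_0=\Theta\tilde G_9\cdots\tilde G_1h$. It equals $\Theta h$ when $s/N$ is near $[0,\max J]$, and $\Theta Gh$ when $s/N$ is near $1$. Hence, for $s/N$ near $0$,
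$$\Psi_0\Delta_r=\Theta Gh\Delta_r=\Theta\Delta h=D\Psi_0.$$
The maps $\Delta_r^j\Psi_0^{-1}D^{-j}$ on the strips $j\le y\le j+1$ therefore fit together smoothly. Their images are the consecutive strips between the curves $\Delta_r^jh^{-1}(\{s=0\})$. These tile the plane, because $\Delta_r$ raises $s$ by $N+o(N)$. This defines $\Psi^{-1}$ and proves 1 and 2.

Since $\tau$ commutes with $\Delta_r$, the map $F$ commutes with $D$. It suffices to study $F$ for $0\le y\le1$. Put $P=\Theta\tau\Theta^{-1}$, so that
$$P(x,y)=\Big(x+a+N\big[\Phi(y+\tfrac1N)-\Phi(y)\big]+\kappa\big[\chi(y+\tfrac1N)-\chi(y)\big],\ y+\tfrac1N\Big).$$
Clearly $P\to f$ in $C^\infty$. Since shears commute with $\tau$, we have $F=P$ outside the strips $y\in I_i'$. On the $i$-th strip, $F=k_iPk_i^{-1}$ with $k_i=\Theta\tilde G_i\Theta^{-1}$.

Over $I_i$ we have $x=\theta+\omega_is+\text{const}$. So near $I_i'$, the map $k_i$ is the time-one map of the Hamiltonian $N^{-1}\chi_i(y)\psi_i(x-\text{const})$. It tends to the identity in $C^\infty$ there, which gives $F\to f$.

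On this region $P$ is the translation by $(a+\omega_i,1/N)$, and $k_i$ commutes with the translation by $(a+\omega_i,0)$. As the derivative of $k_i$ tends to the identity, $F$ raises $y$ by $(1+o(1))/N$. ∎

## 4. Random delays

This section is independent of the geometry. In the application, $\lambda$ is a frequency of a flow and $z(\lambda)$ is the corresponding frequency of the map. We redistribute spectral mass so that the map frequency almost determines a given function of $\lambda$, while the distribution of the map frequency hardly changes.

Fix a compact symmetric set $\Lambda\subset\mathbb R\setminus\{0\}$. A *kernel* is a positive continuous function on $\Lambda\times\mathbb T^n$, given by a finite sum
$$K(\lambda,\xi)=\sum_{k\in\mathbb Z^n}K_k(\lambda)e(k\cdot\xi),$$
for which there are real random variables $(S_j)_{j\in\mathbb Z^n}$ satisfying
$$\mathbb E\,e\big(\lambda(S_{j+k}-S_j)\big)=K_k(\lambda)\qquad(\lambda\in\Lambda,\ j,k\in\mathbb Z^n).$$
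Thus $\int K\,d\xi=1$ and $K(-\lambda,-\xi)=K(\lambda,\xi)$. The constant $1$ is a kernel with $n=0$.

A *signal* is a trigonometric polynomial $d(\lambda,\xi)$ in $\xi$, with coefficients in $C_c^\infty(\mathbb R\setminus\{0\})$, such that $|d|\le1$ and $d(-\lambda,-\xi)=\overline{d(\lambda,\xi)}$.

**Lemma 5.** *Let $K$ be a kernel and $d$ a signal in the same variables. For all sufficiently small $\gamma>0$ and all $l\ge1$, the function*
$$K(\lambda,\xi)\prod_{i=1}^l\Big(1+2\gamma\operatorname{Re}\big[d(\lambda,\xi)e(\xi_{n+i})\big]\Big)\tag{1}$$
*is a kernel on $\Lambda\times\mathbb T^{n+l}$.*

*Proof.* Write $d=\sum_{k\in I}e(k\cdot\xi)\int g_k(t)e(\lambda t)\,dt$, with $I$ finite and nonempty. The $g_k$ are real Schwartz functions of integral zero.

Choose a probability density $g_*$ whose Fourier transform vanishes on $\Lambda$ and which satisfies $g_*(t)\ge c_0/(1+t^2)$ for some $c_0>0$. A wide Fejér density convolved with the Cauchy density will do. For small $\gamma<1/2$, the functions $g_*/|I|+2\gamma g_k$ are nonnegative. They define the law of a pair $(R,V)\in\mathbb R\times I$ with
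$$\mathbb E\,e(\lambda R+V\cdot\xi)=2\gamma d(\lambda,\xi)\qquad(\lambda\in\Lambda).$$

Let $S$ be a random field realizing $K$. Group the layers $\mathbb Z^n\times\{i\}$ into consecutive pairs, choosing each of the two possible pairings with probability $1/2$. For each pair, take independent copies of $S$, of $(R,V)$, and of a variable $W$ with density $g_*$. At position $j$, assign the value $S_j+W$ in the lower layer and $S_{j-V}+R+W$ in the upper layer.

Correlations between different pairs vanish because of $W$. Correlations within one layer have Fourier series $K$. Correlations from a layer to the next equal $\frac12\mathbb E[e(\lambda R)K_{k-V}(\lambda)]$, so they contribute $\gamma dK\,e(\xi_{n+1})$. Those in the opposite direction contribute the complex conjugate. This proves the case $l=1$.

Repeat with the same law of $(R,V)$, padding $V$ with zeros. ∎

Now let $\rho$ be a symmetric probability measure on $\Lambda$, and let $z:\Lambda\to\mathbb T$ be an odd Borel map. A kernel defines a probability measure $\mathbb P_K=K\,d\rho\,d\xi$. Put
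$$Y=(z(\lambda),\xi),\qquad \bar K(z,\xi)=\sum_k\mathbb E_\rho(K_k\mid z)\,e(k\cdot\xi).$$
Under $\mathbb P_K$, the law of $Y$ has density $\bar K$ with respect to $z_*\rho\otimes d\xi$.

**Lemma 6.** *Let $b$ be a bounded Borel function on $\Lambda$ with $b(-\lambda)=\overline{b(\lambda)}$, and let $\varepsilon>0$. There are a kernel $K$ with $n\ge1$ and a continuous function $\beta$ on $\mathbb T^{1+n}$ such that*
$$\|\bar K-1\|_{L^1(z_*\rho\otimes d\xi)}<\varepsilon,\qquad \mathbb E_K|b-\beta(Y)|^2<\varepsilon.$$

*Proof.* We may assume $|b|\le1/2$ and $\varepsilon<1$. Define
$$\mathcal E(K)=\mathbb E_K|b-\mathbb E_K(b\mid Y)|^2,\qquad \mathcal H(K)=\int\bar K\log\bar K\,d(z_*\rho)\,d\xi.$$
Fix $0<t\le\varepsilon/2$. We claim that whenever $\mathcal E(K)\ge\varepsilon$, there is a kernel $K'$ with
$$\mathcal E(K')\le\mathcal E(K)-\varepsilon^2t/8,\qquad \mathcal H(K')\le\mathcal H(K)+5t^2.\tag{2}$$

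Put $d_0=b-\mathbb E_K(b\mid Y)$. Then $|d_0|\le1$, and $d_0$ has the symmetry required of a signal. Smooth approximation, Fejér means and symmetrization give a signal $d$ with $\|d-d_0\|_{L^2(\mathbb P_K)}\le t$.

Choose $l$ large, put $\gamma=\sqrt{t/l}$, and let $K'=K\mathcal L$ be the kernel (1). Write $\zeta_i=e(\xi_{n+i})$. Under $\mathbb P_{K'}$, the pair $(\lambda,\xi)$ has law $\mathbb P_K$. Given this pair, the $\zeta_i$ are independent and $\overline{\zeta_i}$ has mean $\gamma d$.

*The gain.* The variable $X=\gamma\sum_i\overline{\zeta_i}$ has conditional mean $td$, and $\mathbb E|X|^2\le t+t^2\le2t$. Use $\mathbb E_K(b\mid Y)+(\varepsilon/4)X$ as a predictor of $b$. Since
$$\operatorname{Re}\mathbb E_K(d_0\overline d)\ge\mathcal E(K)-t\ge\varepsilon/2,$$
its mean square error is at most $\mathcal E(K)-\varepsilon^2t/4+\varepsilon^2t/8$. This proves the first inequality in (2).

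*The cost.* We have $\bar K'=\bar K\mathcal M$, where $\mathcal M=\mathbb E_K(\mathcal L\mid Y)$ is computed for fixed $\zeta$. Its integral against Haar measure $d\zeta$ is $1$. Let $d_1,d_2$ be conditionally independent copies of $d$ given $Y$. Then
$$\int\mathcal M^2d\zeta=\mathbb E\big[(1+2\gamma^2\operatorname{Re}d_1\overline{d_2})^l\mid Y\big]\le1+2t\,|\mathbb E_K(d\mid Y)|^2+4t^2.$$
Here we used $(1+x/l)^l\le1+x+x^2$ for $|x|\le1$. Since $\mathbb E_K(d_0\mid Y)=0$, we have $\mathbb E_K|\mathbb E_K(d\mid Y)|^2\le t^2$. The inequality $x\log x\le x^2-x$ now gives
$$\mathcal H(K')-\mathcal H(K)=\mathbb E_K\int\mathcal M\log\mathcal M\,d\zeta\le2t^3+4t^2\le5t^2.$$
This proves (2).

Start from $K=1$. After at most $8/(\varepsilon^2t)$ steps we reach a kernel with $\mathcal E(K)<\varepsilon$ and $\mathcal H(K)\le40t/\varepsilon^2$. For small $t$, Pinsker's inequality $\|\bar K-1\|_1^2\le2\mathcal H(K)$ gives the first assertion. Approximating $\mathbb E_K(b\mid Y)$ by a continuous function of $Y$ gives the second. If $n=0$, apply Lemma 5 once with $d=0$. ∎

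## 5. Proof of Proposition 2(a) and (b)

Fix a small $\varepsilon_1>0$, to be determined by $\varepsilon$ at the end of this section.

### 5.1. Choices independent of $q$

Call a function *elementary* if it has the form
$$g=\sum_{0<|m|\le M}g_m(y)e(mx),\qquad g_m\in C_c^\infty(\operatorname{int}J).$$
Choose $M$ and real elementary functions $u^\circ,v^\circ$ within $\varepsilon_1$ of $u,v$. We require that $\|v^\circ\|=1$ and that $v_m^\circ$ has no zero on $\operatorname{supp}u_m^\circ$. The last condition is achieved by adding a small generic complex multiple of a cutoff function for $m>0$, and its conjugate for $-m$. This works because a smooth curve in $\mathbb C$ has area zero.

Regard an elementary $g$ as a function on $\mathcal C$ vanishing outside $\mathbb T\times J$. Then $g\circ\Theta$ does not depend on $\kappa$, and it is bounded and Lipschitz uniformly in $N$. Since $\operatorname{dist}_{\mathcal C}(h,h_c)$ is $\tau$-invariant, Lemma 3 gives $c$ and $h$ such that, for all $N$,
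$$\frac1N\int_{\mathbb T\times[0,2N]}|g\circ\Theta\circ h-g\circ\Theta\circ h_c|^2<\varepsilon_1^2\qquad(g=u^\circ,v^\circ).\tag{3}$$

Take $c$ so large that the intervals $\Lambda_m=m(c+\Phi'(J))$, for $0<|m|\le M$, are disjoint and avoid $0$. Let $\Lambda$ be their union. Each $\lambda\in\Lambda$ is uniquely of the form $m(c+\Phi'(y))$ with $y\in J$. Define
$$z(\lambda)=\lambda+ma\equiv m\phi(y)\pmod1,\qquad \tilde g(\lambda)=g_m(y)\,|m\phi'(y)|^{-1/2}.$$
Then $\sigma_g^f=z_*(|\tilde g|^2d\lambda)$.

Apply Lemma 6 with tolerance $\varepsilon_1$ to $\rho=|\tilde v^\circ|^2d\lambda$ and $b=\tilde u^\circ/\tilde v^\circ$, where $0/0=0$. The symmetry assumptions hold because $u^\circ$ and $v^\circ$ are real. Fix the resulting $K$, $n$ and $\beta$.

### 5.2. The roof

For a large integer $q$, put
$$L=q^n,\qquad \mathbf q=(1,q,\dots,q^{n-1}),\qquad \kappa=\frac1{QL}.$$
Restrict the random field of $K$ to $\{0,\dots,q-1\}^n$, and enumerate this box by $j\mapsto j\cdot\mathbf q$. This gives random variables $S_0,\dots,S_{L-1}$. Subtracting $S_0$ from all of them, we may assume $S_0=0$. For $\lambda\in\Lambda$ and $t\in\mathbb T$,
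$$\mathbb E\,\frac1L\Big|\sum_{j<L}e(\lambda S_j+jt)\Big|^2=\sum_k\prod_{i=1}^n\Big(1-\frac{|k_i|}q\Big)_+K_k(\lambda)\,e(t\,k\cdot\mathbf q).$$
The right side is $K(\lambda,t\mathbf q)+O(1/q)$, uniformly.

Realize the $S_j$ as measurable functions of $w\in(0,1)$. Approximate them in measure by functions in $C_c^\infty(0,1)$, keeping the notation and keeping $S_0=0$. Put
$$\Gamma(w,\lambda,t)=\frac1L\Big|\sum_{j<L}e(\lambda S_j(w)+jt)\Big|^2.$$
Since $0\le\Gamma\le L$, we can choose the approximations, and then $\eta<1/q$, so that the $S_j$ are supported in $J_0=[2\eta,1-\eta]$ and
$$\int_{J_0}\Gamma(w,\lambda,t)\,dw=K(\lambda,t\mathbf q)+O(1/q)\quad\text{uniformly on }\Lambda\times\mathbb T.\tag{4}$$

Choose two more functions, both of mean zero:

- $Z_0\in C_c^\infty(\eta,1)$, with $Z_0'=1$ on $J_0$, taking the constant values $0,-1,0,\dots,-1,0$ on nine successive disjoint closed intervals in $(1-\eta,1)$;
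- $Z_1\in C_c^\infty(0,\eta)$, with maximum $1$. It is needed only for spreading.

Let $A\ge q$ be a multiple of $Q$. Put $N=A^2$ and $S_L=AZ_0$. Define a $1/Q$-periodic function $r$ by
$$r((j+w)\kappa)=S_{j+1}(w)-S_j(w)+AZ_1(w)\qquad(0\le j<L,\ 0\le w\le1).\tag{5}$$
It is smooth and has mean zero. For fixed $q$, we have $r/N\to0$ in $C^\infty$ as $A\to\infty$.

Let $f'_q$ be the map given by Lemma 4. We choose $A=A(q)$ last, so large that each of the finitely many errors that vanish as $A\to\infty$ for fixed $q$ is at most $1/q$. From now on, $o(1)$ refers to $q\to\infty$. In particular, $f'_q\to f$ in $C^\infty$, and its lift $F$ satisfies
$$N(y\circ F-y)=1+o(1)\quad\text{uniformly}.\tag{6}$$

### 5.3. The new map is a twist

The map $\Psi$ identifies $(\mathbb T^2,\mu,f'_q)$ with $(\mathcal C/\Delta_r,\ d\theta\,ds/N,\ \tau)$. The orbits of the vertical flow are the fibres of $w=\theta/\kappa\bmod1$. They are closed, with least period $QT(w)$, where
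$$T(w)=LN+AZ_0(w)+LAZ_1(w).$$
Flowing for time $T(w)$ has the same effect as adding $1/Q$ to $\theta$. Thus $\tau$ rotates the orbit labelled $w$ by the fraction
$$a+\frac1{QT(w)}\tag{7}$$
of its length.

Normalizing the periods to $1$ gives a principal circle bundle over a circle, which is trivial. Let $x'$ be the fibre coordinate in a trivialization, and put $y'=\int_0^wT/(LN)$. Then the invariant measure is $dx'\,dy'$.

As a function of $y'$, the expression (7) has mean $a+1/(QLN)$. Its derivative is nonzero over $J_0$. On the nine chosen intervals it alternates between its mean and the larger rational number $a+1/(Q(LN-A))$. So $f'_q$ is a twist with main annulus $\{w\in J_0\}$, whose area tends to $1$.

### 5.4. Proof of (b)

Let $\nu$ be a limit point of $f'_q$-invariant probability measures $\nu_q$. Then $\nu$ is $f$-invariant. For a smooth periodic function $\psi(y)$, equation (6) gives, along the relevant subsequence,
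$$0=N\int(\psi\circ f'_q-\psi)\,d\nu_q\longrightarrow\int\psi'(y)\,d\nu.$$
Hence the $y$-marginal of $\nu$ is Lebesgue measure. For almost every $y\in J$, the number $\phi(y)$ is irrational, so the conditional measure on that circle is uniform. Thus $\nu=\mu$ on $M_f$.

### 5.5. The spectral computation

We will use the following averaging fact. If $G(\lambda,\xi)$ is bounded, measurable in $\lambda$ and continuous in $\xi$, then
$$\int_\Lambda G(\lambda,N\lambda\mathbf q)\,d\lambda\longrightarrow\int_\Lambda\int_{\mathbb T^n}G\,d\xi\,d\lambda.\tag{8}$$
Indeed, Fejér means and dominated convergence reduce this to $G=G_k(\lambda)e(k\cdot\xi)$. If $k\ne0$, then $k\cdot\mathbf q$ is a nonzero integer for large $q$, and the Riemann–Lebesgue lemma applies.

Let $g$ be elementary. On the fundamental domain $0\le s<N+r(\theta)$, define
$$V_m(\theta,s)=e(m\theta)B_m(s),\qquad B_m(s)=g_m(s/N)\,e\big(mN\Phi(s/N)+mcs\big).$$
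On this domain $\sum_mV_m=g\circ\Theta\circ h_c$. By Lemma 4, the function $g$ itself is represented there by $g\circ\Theta\circ h$.

Write $\hat B_m(\lambda)=\int B_m(s)e(-\lambda s)\,ds$. After the substitution $s=Ny$, the phase is $N(m\Phi(y)+mcy-\lambda y)$. It has at most one critical point in $J$, and that point is nondegenerate. Stationary phase therefore gives, pointwise,
$$N^{-1}|\hat B_m|^2\longrightarrow1_{\Lambda_m}|\tilde g|^2.\tag{9}$$
By Plancherel's theorem, both sides have integral $\|g_m\|^2$. Scheffé's lemma shows that (9) also holds in $L^1(\mathbb R)$.

Let $\Pi_m$ be the orthogonal projection onto functions supported in $\{w\in J_0\}$ whose frequencies for the vertical flow lie in $\Lambda_m$. The ranges of the $\Pi_m$ are mutually orthogonal, invariant under $\tau$, and contained in $\mathcal G_{f'_q}$. Put
$$Wg=\sum_m\Pi_mV_m.$$
The operator $W$ is linear and sends real functions to real functions.

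We compute the flow spectral measure of $\Pi_mV_m$. Fix $w\in J_0$ and write $T=T(w)$. Along the orbit of $(w\kappa,0)$, for $0\le t<T$, the function $V_m$ equals
$$e(mw\kappa)\sum_{j<L}e(mj\kappa)\,B_m(t-jN-S_j(w)).$$
It is multiplied by $e(m/Q)$ when $t$ increases by $T$. Its frequencies are therefore the $\lambda$ with $\lambda T\in m/Q+\mathbb Z$. The corresponding coefficients have squared modulus
$$LT^{-2}\,|\hat B_m(\lambda)|^2\,\Gamma(w,\lambda,N\lambda-m\kappa).$$

The orbits carry the weight $T\,dw/(LN)$. Along each branch $\lambda=(k+m/Q)/T(w)$ we have $|d\lambda|=|\lambda|A\,dw/T$. Thus the flow spectral measure of $\Pi_mV_m$ has, on $\Lambda_m$, the density
$$\frac{|\hat B_m(\lambda)|^2}{N}\cdot\frac1{|\lambda|A}\sum_{\substack{w\in J_0\\ \lambda T(w)\in m/Q+\mathbb Z}}\Gamma(w,\lambda,N\lambda-m\kappa).$$

The second factor is a Riemann sum of mesh $1/(|\lambda|A)$ for the integral in (4). For fixed $q$, the integrand is bounded and Lipschitz in $w$, uniformly in its other arguments. The Riemann sum error therefore vanishes uniformly as $A\to\infty$. Also $\kappa\mathbf q=O(1/q)$. So the second factor is $K(\lambda,N\lambda\mathbf q)+o(1)$, uniformly on $\Lambda_m$. By (9), the density is
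$$|\tilde g(\lambda)|^2K(\lambda,N\lambda\mathbf q)+o(1)\quad\text{in }L^1(\Lambda_m).\tag{10}$$

By (8), its integral tends to $\|g_m\|^2=\|V_m\|^2$. Hence $\|V_m-\Pi_mV_m\|\to0$, and (3) gives
$$\|Wg-g\|\le\varepsilon_1+o(1)\qquad(g=u^\circ,v^\circ).\tag{11}$$

Adding $a$ to $\theta$ multiplies $\Pi_mV_m$ by $e(ma)$. So $\tau$ multiplies its component of flow frequency $\lambda$ by $e(z(\lambda))$. Summing (10) over $m$, we obtain in total variation
$$\sigma^{f'_q}_{Wg}=z_*\big(|\tilde g|^2K(\lambda,N\lambda\mathbf q)\,d\lambda\big)+o(1).\tag{12}$$
By polarization, the analogous formula holds for the cross-spectral measure of any two elementary functions.

### 5.6. Proof of (a)

Since $Q$ divides $N$, we have $N\lambda\equiv Nz(\lambda)\pmod1$. For $g=v^\circ$, the main term of (12) is therefore $\bar K(z,Nz\mathbf q)\,\sigma^f_{v^\circ}$. By (8) and Lemma 6, its distance from $\sigma^f_{v^\circ}$ is at most $\varepsilon_1+o(1)$. As $v$ is flat and $\|v-v^\circ\|\le\varepsilon_1$,
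$$\|\sigma^{f'_q}_{Wv^\circ}-dz\|\le3\varepsilon_1+o(1).$$

Let $\beta_q(z)=\beta(z,Nz\mathbf q)$, which is bounded independently of $q$. Let $U$ be the Koopman operator of $f'_q$. The polarized form of (12) gives
$$\|Wu^\circ-\beta_q(U)Wv^\circ\|^2=\int|b(\lambda)-\beta(z(\lambda),N\lambda\mathbf q)|^2K(\lambda,N\lambda\mathbf q)\,d\rho+o(1).$$
By (8) and Lemma 6, this is at most $\varepsilon_1+o(1)$.

Apply Lemma 1 to $Wv^\circ\in\mathcal G_{f'_q}$. We obtain a real flat $v'$ whose cyclic space contains $Wv^\circ$. By (11),
$$\|v'-v\|\le\sqrt{3\varepsilon_1}+2\varepsilon_1+o(1),\qquad \operatorname{dist}(u,Z_{f'_q}(v'))\le\sqrt{\varepsilon_1}+2\varepsilon_1+o(1).$$
Choosing $\varepsilon_1$ small proves (a).

## 6. Proof of Proposition 2(c) and (d)

We work in the plane, in the lifted chart of $f$. For $j\in\mathbb Z$, write
$$\Delta_r^{-j}(\theta,s)=(\theta+j\kappa,\ s-jN-r^{(j)}(\theta)).$$
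For $j\ge1$ we have $r^{(j)}(\theta)=\sum_{0\le i<j}r(\theta+i\kappa)$. By the term $AZ_1$ in (5), this function oscillates by at least $A$ on every interval of length $2\kappa$.

Suppose that $\Psi(\theta,s)=(x,y)$ with $y\in J+j$. Lemma 4 gives $(x,y-j)=\Theta h\Delta_r^{-j}(\theta,s)$. Since $h-\mathrm{id}$ is bounded,
$$x=\theta+j\kappa+N\Phi(y)+O(1),\qquad Ny=s-r^{(j)}(\theta)+O(1).\tag{13}$$
The constants depend only on $h$, and not on $q$ or $j$.

### Proof of (c)

Choose an integer $R$ such that the $\hat H$-image of any square of side $2R$ contains the ball of radius $p+1$ about the image of its centre. Fix $y_*\in\operatorname{int}J$ with $\Phi'(y_*)\ne0$.

Consider an arc with $y'$-extent at most $1$ and $x'$-extent at least $R_0$ in the new chart. Its $\theta$-extent is at most $\kappa$. Since $\Delta_r^{QL}(\theta+1,s)=(\theta,s+QT)$, the new circles have homology class $(1,QL)$ in the old chart. So if $R_0$ is large, depending on $q$, the arc crosses all the strips $y\in J+j$ with $|j-j_0|\le R$, for some $j_0$.

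By (13), in these strips the arc satisfies $x=x_0+N\Phi(y)+O(R)$, with a single constant $x_0$. Take the square of side $2R$ centred at $(x_0+N\Phi(y_*),\,y_*+j_0)$. By the intermediate value theorem, each point of this square with $y\in y_*+\mathbb Z$ lies within $O(R/N)$ of the arc.

The circle $H(\mathbb T\times\{y_*\})$ meets every ball of radius $1/(2p)$, and $\hat H$ is Lipschitz. Hence, for large $q$, the image of every such arc is $p$-spread.

### Proof of (d)

Let $O=\hat H^{-1}(B)$. Its projection to $\mathbb T^2$ meets every horizontal circle, because $f$ is $p$-dense. Let $R_0$ be the constant for which $f$ is $p$-folded. It suffices to show that, for large $k$ and $q$, the set $F^k(O)$ contains an arc of vertical extent at most $1$ and horizontal extent at least $R_0$. We may replace $O$ by any integer translate. Note that $J\supset[0.1,0.9]$.

*Case 1: $k\le0.6N$.* Fix a vertical segment in a translate of $O$, with heights in $[0.1,0.2]$. Its first $k$ iterates stay over $J$, where $F=P$. Along the segment, the derivative of $x\circ F^k$ with respect to $y$ is
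$$N\big(\phi(y+k/N)-\phi(y)\big).$$
This has constant sign and modulus at least $k\min_J|\phi'|$. For large $k$, the image is the required arc.

*Case 2: $k>0.6N$.* The function $\Phi'$ has at most one zero in $J$. Choose a union $J_2\subset J$ of at most two closed intervals on which $\Phi'\ne0$. Choose it so that its interior contains a compact set $J_1$ of measure greater than $0.9$.

Almost every point of $\mathbb T\times[0.5,0.8]$ has an $f$-orbit dense in its circle, and so enters the projection of $O$. Hence there are a set $E\subset\mathbb T\times[0.5,0.8]$ of area greater than $0.2$, an integer $i_0$ and a radius $r_0>0$ with the following property. Each point of $E$ has an $f$-iterate of order at most $i_0$ that is the projected centre of a $2r_0$-ball in $O$. For large $q$, the same holds for $f'_q$ with radius $r_0$.

By preservation of area, $(f'_q)^k$ sends some point of $E$ into $\mathbb T\times J_1$. Replace this point by the iterate just described. By (6), this changes its height, and that of its $k$-th image, by $o(1)$. We obtain a point $\Psi(\theta,s)$ such that:

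- its height lies in $[0.5,0.81]$;
- its $r_0$-ball lies in an integer translate of $O$;
- its $F^k$-image has height within $o(1)$ of $J_1+j$, for some integer $j$.

By (6), the last height exceeds $1.05$ for large $q$. Thus $j\ge1$.

The maps $\Theta h$ are uniformly Lipschitz, and $\kappa\to0$. So for large $q$, the arc $\Psi([\theta,\theta+2\kappa]\times\{s\})$ lies in that $r_0$-ball. Its $F^k$-image is
$$\alpha=\Psi\big([\theta+ka,\ \theta+ka+2\kappa]\times\{s+k\}\big).$$

If $\alpha$ stays over $J_2+j$, the second formula in (13) shows that $Ny$ oscillates by at least $A-O(1)$ along $\alpha$. Otherwise, follow $\alpha$ until it first reaches the boundary of that region. Along this subarc, $Ny$ oscillates by at least a fixed positive multiple of $N$.

In either case we have an arc over a single component of $J_2+j$, where $|\Phi'|$ is bounded below. Its vertical extent is at most $1$. By the first formula in (13), its horizontal extent tends to infinity with $q$, uniformly in $k$. This proves (d), and completes the proofs of Proposition 2 and the Theorem. ∎
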